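# Linear and nonlinear motion of the degree-one soliton for equivariant Schrödinger maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bejenaru and Tataru proved that the degree-one harmonic map is stable under the equivariant Schrödinger map flow in a space $X$ with low-frequency weight $|\log\xi|^{-1}$. We work in a larger space with weight $|\log\xi|^{-3/2}$. For small data in this space, the soliton follows the path predicted by the linearized equation, over infinite times and arbitrarily large distances. We deduce stability for a strictly larger class of data, asymptotic stability in $X$, solutions following any prescribed path of solitons, and solutions that never converge. The exponent $3/2$ is sharp.

## 1. Introduction

We study
$$u_t=u\times\Delta u,\qquad u:\mathbb R\times\mathbb R^2\to\mathbb S^2\subset\mathbb C\times\mathbb R,$$
in the class $\Sigma$ of finite energy maps $u=(U(r)e^{i\theta},u_3(r))$ with $u_3(0)=-1$ and $u_3(\infty)=1$. The energy $\mathcal E(u)=\frac12\int|\nabla u|^2$ attains its minimum $4\pi$ at the solitons
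$$Q_z=\Big(2zh_\mu e^{i\theta},\frac{r^2-\mu^2}{r^2+\mu^2}\Big),\qquad h_\mu=\frac r{r^2+\mu^2},\quad \mu=|z|,\quad z\in\mathbb C\setminus\{0\}.$$
Write $Q=Q_1$, $h=h_1$ and $\mathcal A_K=\{K^{-1}\le|z|\le K\}$.

Functions of $r$ are integrated against $r\,dr$. We put $Df=|f_r|+|f|/r$, $\dot H^1_e=\{f:Df\in L^2\}$ and $H^1_e=\dot H^1_e\cap L^2$. The linearization at $Q$ is $i\phi_t=H\phi$, where $H=H_1$ and
$$H_\mu=-\Delta_1-V_\mu,\qquad \Delta_1=\partial_r^2+\frac1r\partial_r-\frac1{r^2},\qquad V_\mu=\frac{8\mu^2}{(r^2+\mu^2)^2}.$$
We have $H_\mu h_\mu=0$. The group $e^{-itH}$ acts on $\dot H^1_e$, as a bounded perturbation of $e^{it\Delta_1}$.

### Previous results

In equivariance classes $m\ge3$, the solitons are asymptotically stable in the energy space [GKT, GNT]. For $m=2$, Bejenaru, Pillai and Tataru [BPT] proved global existence near the solitons and stability in $\dot B^1_{2,1}$. For $m=1$, finite time blow-up can occur [MRR, Pe, JXYZ].

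To my knowledge, the best global results near $Q$ for $m=1$ remain those of Bejenaru and Tataru [BT]. With $P^H_k$ localizing to $\sqrt H\approx2^k$, let
$$\|f\|_X=\Big(\sum_{k\ge0}4^k\|P_k^Hf\|_2^2\Big)^{1/2}+\sum_{k\ge1}k^{-1}\|P^H_{-k}f\|_2 .$$
This norm is applied to the components of $u-Q$ on $\theta=0$.

* By [BT, Theorem 1.3], data close to $Q$ in $X$ give global solutions that stay close to $Q$ in $X$. No convergence is asserted.
* By [BT, Theorem 1.4], a solution can start $\epsilon\gamma$-close in $\dot H^1$ to one soliton and end $\gamma|\log\epsilon|^{-1}$-close to another, at a small distance $\gamma$ from the first.

### New results

Let $\Pi_k$ be the ordinary Fourier projection to $2^{-k}<|\xi|\le2^{1-k}$. For functions on $\mathbb R^2$ vanishing at infinity, set
$$\|f\|_Y=\|\nabla f\|_2+\sum_{k\ge1}k^{-2}\|\Pi_kf\|_2+\Big(\sum_{k\ge1}k^{-3}\|\Pi_kf\|_2^2\Big)^{1/2}.$$
A complex function $f(r)$ is identified here with $f(r)e^{i\theta}$.

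Fix $0\le\chi\in C_c^\infty(1,2)$ with $\int\chi\,dr=1$. The functional $\ell(f)=\int\chi f h^{-1}dr$ reads off the coefficient of $h$ in $f$. The tangential part of the initial perturbation is
$$\phi_0=\tfrac12(u_0-Q)|_{\theta=0}\cdot\Big(\frac{r^2-1}{r^2+1},\ i,\ -2h\Big).$$
Define the **linear path**
$$\zeta(t)=1+\ell(e^{-itH}\phi_0).$$
Smallness in $Y$ does not force $\zeta$ to stay near $1$.

**Theorem 1.** For every $K\ge2$ there are $\delta_K,C_K>0$ with the following property. Let $u_0\in\Sigma$ and $\delta=\|u_0-Q\|_Y\le\delta_K$. Suppose that $\zeta(t)\in\mathcal A_K$ for $0\le t<T_*$, where $T_*\le\infty$. Then the solution exists on $[0,T_*)$ and
$$\sup_{0\le t<T_*}\|u(t)-Q_{\zeta(t)}\|_Y\le C_K\delta .$$
If $T_*=\infty$, then $u(t)-Q_{\zeta(t)}\to0$ in $L^\infty$ and in $H^1_{\rm loc}$. Moreover the radiation scatters: $e^{it\tilde H}\psi(t)$ converges in $L^2$, with $\psi$ and $\tilde H$ as in Section 2.

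The same holds backward in time, by the symmetry $(t,U)\mapsto(-t,\bar U)$. Define the norm
$$\|u_0-Q\|_*=\|u_0-Q\|_Y+\sup_{t\in\mathbb R}|\zeta(t)-1|.$$

**Corollary 2 (stability).**

(a) If $\|u_0-Q\|_*$ is small, then $u$ is global and $\sup_t\|u(t)-Q\|_*\lesssim\|u_0-Q\|_*$.

(b) Conversely, if $u$ is global and $\gamma=\sup_t\|u(t)-Q\|_Y$ is small, then $\|u_0-Q\|_*\lesssim\gamma$.

(c) If $\|u_0-Q\|_X$ is small, then $\|u_0-Q\|_*\lesssim\|u_0-Q\|_X$. In this case $u(t)\to Q$ in $L^\infty\cap H^1_{\rm loc}$ as $t\to\pm\infty$, and the radiation scatters.

(d) There are data with $\|u_0-Q\|_*$ arbitrarily small and $u_0-Q\notin X$, for which $u(t)$ has no limit in $L^\infty$ as $t\to\infty$.

**Corollary 3 (arbitrary motion).** Let $\eta>0$. Each of the following occurs for some $u_0\in\Sigma$ with $\|u_0-Q\|_Y<\eta$ whose solution exists for all $t\ge0$.

(a) Given a continuous $\Gamma:[0,\infty]\to\mathbb C\setminus\{0\}$ with $\Gamma(0)=1$: for some $\lambda>0$ we have $\sup_{t\ge0}\|u(t)-Q_{\Gamma(t/\lambda)}\|_Y<\eta$, and $u(t)\to Q_{\Gamma(\infty)}$ in $L^\infty$.

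(b) Given $z_\infty\ne0$: the solution is global, and $u(t)\to Q_{z_\infty}$ in $L^\infty$ as $t\to\pm\infty$.

(c) Given $K$: every $Q_z$ with $z\in\mathcal A_K$ is an $L^\infty$ limit point of $u(t)$ as $t\to\infty$.

**Theorem 4 (sharpness).** There are $c>0$ and global solutions $u^n$ such that, for every $s>3/2$,
$$\|\nabla(u^n_0-Q)\|_2+\sum_{k\ge1}k^{-s}\|\Pi_k(u_0^n-Q)\|_2+\sup_t\|De^{-itH}\phi_0^n\|_2\longrightarrow0,$$
while $\sup_t\|\nabla(u^n(t)-Q)\|_2\ge c$.

So Theorem 1 and Corollary 2(a) become false if $k^{-3}$ in the definition of $Y$ is replaced by $k^{-p}$ with $p>3$. Unlike the instability in [BT], this one is invisible to the linearized flow.

We do not reprove the persistence of the $X$ norm or the Lipschitz dependence obtained in [BT]. We make no claim about paths that reach $0$ or $\infty$.

### Method and credit

The main step is a scalar equation for the soliton parameter, which reads schematically
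$$\int_0^t z'(s)\log\frac{c\,(t-s)}{|z(s)|^2}\,ds=\text{data}+\text{small error}.$$
Related nonlocal laws occur for the harmonic map heat flow [DPW, WZZ]. Prescribed motion of the scale is known for wave maps [Pi], and eternal oscillation for the $2$-equivariant heat flow [GNT].

At the energy level we use the Hasimoto transform [CSU, GKT] and the linear theory of [KST, BT]. At low frequency we use the undifferentiated equation and the free flow. The nonlinear stability theorem of [BT] is not used.

Implicit constants may depend on $K$, but never on the time interval.

## 2. Cited results

Put $L_\mu=h_\mu\partial_rh_\mu^{-1}$. Then $H_\mu=L_\mu^*L_\mu$ and
$$\tilde H_\mu:=L_\mu L_\mu^*=-\Delta+\tilde V_\mu,\qquad \tilde V_\mu=\frac4{r^2}-\frac4{r^2+\mu^2}.$$
Write $L=L_1$ and $\tilde H=\tilde H_1$.

**(T1)** [GKT, Theorem 1.4]. For $u_0\in\Sigma$ with energy near $4\pi$, there is a unique solution in $C_t\Sigma$ for a time comparable to the squared scale of the nearest soliton. It conserves energy, depends continuously on $u_0$ in $\dot H^1$, and propagates $\dot H^2$ regularity.

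**(T2)** [BT, Section 3]. When it is small, $\|\nabla(u-Q_z)\|_2$ controls $\|u-Q_z\|_\infty$ and $\|(u-Q_z)/r\|_2$. Let $\psi$ be the complex coordinate of $u_r-r^{-1}u\times u_\theta$ in the Coulomb frame. It depends continuously on $u$, with values in $L^2$, and
$$\varepsilon^2:=\|\psi\|_2^2=(\mathcal E(u)-4\pi)/\pi.$$
If $u_0-Q\in H^2$, then $\psi\in C_tH^1_e$ and
$$i\psi_t+\Delta\psi=\Big(\frac{2(1-u_3)}{r^2}-\frac{|\psi|^2}2+A\Big)\psi,\qquad |A|\le\int_r^\infty\Big(|\psi|^2+\frac{2|U||\psi|}s\Big)\frac{ds}s.\tag{2.1}$$

**(T3)** [BT, Section 5]. Let $\|\psi\|_S=\|\psi\|_{L^4L^4}+\|\langle r\rangle^{-9/8}\psi\|_{L^2L^2}$, with time norms written first. If $(i\partial_t-\tilde H)\psi=F_1+F_2$, then
$$\|\psi\|_{L^\infty L^2}+\|\psi\|_S\lesssim\|\psi(0)\|_2+\|F_1\|_{L^{4/3}L^{4/3}}+\|\langle r\rangle^2F_2\|_{L^2L^2}.\tag{2.2}$$
By scaling, this holds uniformly for $\tilde H_\nu$ with $\nu$ in a compact subset of $(0,\infty)$.

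**(T4)** [KST], [BT, Section 4]. We have $H^1_e\subset X\subset\dot H^1_e$. The operators $H$ and $\tilde H$ have real generalized eigenfunctions $\phi_\xi$ and $\psi_\xi$, with eigenvalue $\xi^2$. These define unitary diagonalizations onto $L^2(\mathbb R_+,d\xi)$. For small $\xi$,
$$\ell(\phi_\xi)\approx\xi^{-1/2}|\log\xi|^{-1}.\tag{2.3}$$
For $j=0,1$,
$$|(\xi\partial_\xi)^j\psi_\xi(r)|\lesssim\begin{cases}\xi^{1/2}\log(2+r)/\log(2+1/\xi),&r\xi\le1,\\ r^{-1/2}(r\xi)^j,&r\xi\ge1.\end{cases}\tag{2.4}$$

We also use some elementary properties of $Y$. We have $H^1\subset Y\subset\dot H^s$ for $0<s\le1$, and so $\|f\|_4\lesssim\|f\|_Y^{2/3}\|\nabla f\|_2^{1/3}$. For a function of $r$, let $\hat f(\xi)=\int fJ_1(r\xi)\,r\,dr$. Since $|J_1(x)|\lesssim x^{-1/2}$,
$$|f(r)|\lesssim r^{-1/2}\|f\|_Y.\tag{2.5}$$
Since $\hat h=O(1/\xi)$, we have $\|\Pi_kh\|_2\lesssim1$ and $h\in Y$. It follows that $z\mapsto Q_z-Q$ is locally Lipschitz into $Y$.

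## 3. Coordinates

In the stereographic coordinate $f=U/(1+u_3)$, the soliton $Q_z$ is $f=z/r$. Define $w$ by
$$f=\frac{z/r+w}{1-\bar zw/r}.$$
Thus $w$ is the stereographic coordinate after a rotation of the sphere. This rotation is $I+O(\langle r\rangle^{-1})$, and its $r$-derivative is $O(\langle r\rangle^{-2})$. For $u$ near $Q_z$ in $\dot H^1$, it follows that
$$\|\nabla(u-Q_z)\|_2\approx\|Dw\|_2,\qquad\|u-Q_z-2(we^{i\theta},0)\|_{H^1}\lesssim\|Dw\|_2+\|w\|_4^2,\tag{3.1}$$
$$|U|\lesssim h+|w|,\qquad|u_3-(Q_z)_3|\lesssim h|w|+|w|^2.\tag{3.2}$$
In particular $\|u-Q_z\|_Y\approx\|w\|_Y$ when either is small.

**The equation for $w$.** With $q_\pm=f_r\pm f/r$, the Schrödinger map equation is
$$f_t=i\Big(\partial_rq_+-\frac{2\bar fq_+q_-}{1+|f|^2}\Big),\qquad\text{and}\qquad|\psi|=\frac{2|q_+|}{1+|f|^2}.$$
Let $z=z(t)$, $e_\mu=(r^2+\mu^2)^{-1}$ and $G=(1+\mu^2/r^2)(1-\bar zw/r)^{-2}$. Differentiation gives
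$$f_t/G=w_t+z'h_\mu-2i\operatorname{Im}(\bar zz')e_\mu w+\bar z'h_\mu w^2,$$
$$q_+/G=P_+:=L_\mu w-2\bar ze_\mu w^2,\qquad q_-/G=P_-:=2w_r-L_\mu w-2ze_\mu .$$
We also have $1+|f|^2=|G|(1+|w|^2)$ and
$$\frac{G_r}G-\frac{2\bar fq_-}{1+|f|^2}=\frac{2\mu^2e_\mu}r-\frac{2\bar wP_-}{1+|w|^2}.$$
Since $-L_\mu^*=\partial_r+2\mu^2e_\mu/r$, we obtain $|\psi|=2|P_+|/(1+|w|^2)$ and
$$iw_t-H_\mu w=-iz'h_\mu+N,\tag{3.3}$$
where
$$N=-2\bar zL_\mu^*(e_\mu w^2)+\frac{2\bar wP_+P_-}{1+|w|^2}-2\operatorname{Im}(\bar zz')e_\mu w-i\bar z'h_\mu w^2.$$
These identities extend by continuity to points where $f=\infty$. By approximation, they hold in distributions for the solutions of (T1). For $|w|\le1$,
$$|N|\lesssim|w|(Dw)^2+\langle r\rangle^{-2}|w|Dw+\langle r\rangle^{-2}|z'||w|+\langle r\rangle^{-1}|z'||w|^2.\tag{3.4}$$

**The choice of $z$.** We impose $\ell(w)=0$. At fixed $u$ we have $dw=-h_\mu dz+O(|w||dz|)$, and $\ell(h_\mu)\gtrsim1$. So the implicit function theorem determines $z$ near any given soliton. Along a solution $z$ is $C^1$, because $u\in C_tH^1\cap C^1_tH^{-1}$ on $1<r<2$. For the data of Theorem 1,
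$$|z(0)-1|+\|w(0)\|_Y+\varepsilon\lesssim\delta.$$

Call $[0,T]$ **admissible** if $u$ and this decomposition exist on it, with $(4K)^{-1}<|z|<4K$ and $\|w\|_\infty<\eta_K$. Here $\eta_K$ is a small constant, and $\delta_K\ll\eta_K$.

**Lemma 5.** On an admissible interval, $|z'|\lesssim\|\psi\|_{L^2(1,2)}$ and
$$Dw\lesssim|\psi|+\langle r\rangle^{-2}\|\psi\|_{L^2(1,2)}+1_{r<1}\int_r^1|\psi|\frac{ds}s+\frac{1_{r>1}}{r^2}\int_1^r|\psi|\,s\,ds.\tag{3.5}$$

*Proof.* We have
$$(w/h_\mu)_r=P_+/h_\mu+2\bar ze_\mu w\,(w/h_\mu),\qquad \int_0^\infty|\bar ze_\mu w|\,dr\lesssim\eta_K.$$
A weighted average of $w/h_\mu$ over $(1,2)$ vanishes, so $\|w\|_{L^\infty(1,2)}\lesssim\|\psi\|_{L^2(1,2)}$. Gronwall's inequality, started at $r=1$, now gives (3.5). For the bound on $z'$, apply $\ell$ to (3.3) and use $\ell(w_t)=0$. ∎

By Hardy's inequalities, $Dw$ is therefore controlled by $\psi$ in $L^2$, in $L^4$, in $\langle r\rangle^{9/8}L^2$ and in $r^{-1/2}L^\infty(r\ge1)$. In particular
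$$\|w\|_\infty+\|Dw\|_2+|z'|\lesssim\varepsilon.$$
By (T1), admissibility can be lost only if $|z|$ reaches $4K$ or $(4K)^{-1}$.

## 4. Dispersion at the energy level

The scale is not nearly constant, but it varies slowly, and this suffices.

**Lemma 6.** If $(4K)^{-1}\le\mu(t)\le4K$ and $\|\mu'\|_\infty$ is small depending on $K$, then (2.2) holds for $\tilde H_{\mu(t)}$.

*Proof.* Let $\rho=\langle r\rangle^{-2}$ and write $\tilde V_\nu-\tilde V_1=\rho^2b_\nu$. The function $b_\nu$ is bounded, and Lipschitz in $\nu$. By (2.2), the causal operators
$$\mathcal G_\nu F=-i\int_{-\infty}^t\rho\, e^{-i(t-s)\tilde H_\nu}\rho F(s)\,ds$$
are uniformly bounded on $L^2L^2$. Duhamel's formula gives $(I+\mathcal G_\nu b_\nu)(I-\mathcal G_1b_\nu)=I$. Writing $\|\cdot\|_T$ for the $L^2L^2$ norm over $t<T$, we get
$$\|y\|_T\lesssim\|(I-\mathcal G_1b_\nu)y\|_T.\tag{4.1}$$

The operator $\mathcal G_1$ is a Fourier multiplier in time, with symbol
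$$\mathcal R(\tau)=\int_0^\infty\frac{\mathcal D(\sigma)\,d\sigma}{\tau+i0-\sigma},\qquad\mathcal D(\xi^2)=\frac{\rho\psi_\xi\otimes\rho\psi_\xi}{2\xi}.$$
By (2.4), $\|\mathcal D\|+\|\sigma\mathcal D'\|\lesssim|\log\sigma|^{-2}$ for $\sigma\le1/2$. For $\sigma\ge1/2$, we have $\|\mathcal D\|\lesssim\sigma^{-1/2}$ and $\|\mathcal D'\|\lesssim\sigma^{-1}$.

Decompose $\mathcal D$ smoothly into dyadic pieces. Each piece contributes to $\mathcal R$ a continuous function vanishing at infinity. Its size is $O(j^{-2})$ for $\sigma\approx2^{-j}$, and $O(j2^{-j/2})$ for $\sigma\approx2^j$. These bounds are summable, so $\mathcal R$ is bounded and uniformly continuous in operator norm.

Extend $\mu$ by constants outside $[0,T]$, and put $y=1_{[0,T]}\rho\psi$. Take a real $\vartheta\in C_c^\infty(-1,1)$ with $\int\vartheta^2=1$, and set $\vartheta_s(t)=\lambda^{-1/2}\vartheta((t-s)/\lambda)$. Then
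$$(I-\mathcal G_1b_{\mu(s)})\vartheta_sy=\vartheta_s(I-\mathcal G_1b_\mu)y+[\vartheta_s,\mathcal G_1]b_\mu y+\mathcal G_1(b_\mu-b_{\mu(s)})\vartheta_sy.$$
Apply (4.1), square, and integrate in $s$. The last term contributes $O(\lambda^2\|\mu'\|_\infty^2)\|y\|_T^2$. By Plancherel, the commutator contributes at most
$$C\|y\|_T^2\,\sup_\tau\int|\hat\vartheta(\sigma)|^2\,\|\mathcal R(\tau+\sigma/\lambda)-\mathcal R(\tau)\|^2d\sigma .$$
Both are absorbed if we take $\lambda$ large and then $\|\mu'\|_\infty$ small. Thus $\|y\|_T\lesssim\|(I-\mathcal G_1b_\mu)y\|_T$.

By Duhamel's formula, the last quantity is bounded by the right side of (2.2). Finally, apply (2.2) for $\tilde H_1$ with the additional forcing $\rho b_\mu y$. ∎

**Proposition 7.** On an admissible interval,
$$\|Dw\|_{L^\infty L^2}+\|Dw\|_S+\|r^{1/2}Dw\|_{L^4L^\infty(r\ge1)}+\|z'\|_{L^2\cap L^\infty}\lesssim\varepsilon.\tag{4.2}$$
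If every $[0,T]$ is admissible, then $e^{it\tilde H}\psi(t)$ converges in $L^2$.

*Proof.* First let $u_0-Q\in H^2$. By (2.1), $(i\partial_t-\tilde H_\mu)\psi=F:=\mathcal V\psi$. By (3.2), Lemma 5 and Hardy's inequality,
$$\|\mathcal V\|_{L^2L^2}\lesssim\|\langle r\rangle^{-2}(Dw+|\psi|)\|_{L^2L^2}+\|Dw+|\psi|\|_{L^4L^4}^2\lesssim\|\psi\|_S+\|\psi\|_S^2.$$
Lemma 6 gives $\|\psi\|_S\lesssim\varepsilon+\|\psi\|_S^2+\|\psi\|_S^3$. By continuity in $T$,
$$\|\psi\|_S+\|F\|_{L^{4/3}L^{4/3}}\lesssim\varepsilon.$$

For the $L^4L^\infty$ bound we remove the singularity of $\tilde V_\mu$. Let $a(r)$ be smooth for $r>0$, equal to $2/r$ near $0$, and zero for $r\ge1$. Put $y=\psi-\int_r^\infty a\psi\,ds$. Then $y\in C_tH^1(\mathbb R^2)$, and $y=\psi$ for $r\ge1$. Two integrations by parts give
$$iy_t+\Delta y=(\tilde V_\mu+2a')\psi+\int_r^\infty\big[(s(a/s)')'-a\tilde V_\mu\big]\psi\,ds+F-\int_r^\infty aF\,ds.$$
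This holds on all of $\mathbb R^2$, since a point has zero $H^1$ capacity.

Here $\tilde V_\mu+2a'=O(\langle r\rangle^{-4})$, and the bracket is $O(s^{-1}1_{s\le1})$. So the first two terms are $O(\varepsilon)$ in $\langle r\rangle^{-2}L^2L^2$. The last two are $O(\varepsilon)$ in $L^{4/3}L^{4/3}$.

For radial $f$ we have
$$\|r^{1/2}e^{it\Delta}f\|_{L^4L^\infty}+\|e^{it\Delta}f\|_{L^4L^4}+\sup_r\|e^{it\Delta}f(r)\|_{L^2_t}\lesssim\|f\|_2.$$
The first bound follows by $TT^*$ from the kernel estimate $|t|^{-1}|J_0(rs/2t)|\lesssim|t|^{-1/2}(rs)^{-1/2}$. The second is the Strichartz estimate, and the third is Plancherel in $t$. The Christ–Kiselev lemma [CK] now gives $\|r^{1/2}y\|_{L^4L^\infty}\lesssim\varepsilon$. Lemma 5 yields (4.2).

For general data, approximate by data in $Q+H^2$ and use (T1) and (T2). The bounds pass to the limit. So does the equation $(i\partial_t-\tilde H)\psi=\rho^2b_\mu\psi+F$, with $F$ a weak limit in $L^{4/3}L^{4/3}$. Scattering follows by applying (2.2) to the Duhamel integral over late time intervals. ∎

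## 5. A logarithmic Volterra operator

This section concerns functions of time only. Let $\gamma_E$ be Euler's constant, and put
$$m(p)=\beta+\log(1+1/p),\qquad\beta=\log4-1-2\gamma_E+i\pi/2.$$
The function $m$ is analytic off $[-1,0]$. Its only zero is $p_0=(e^{-\beta}-1)^{-1}$, which has negative real part.

Let $\kappa$ be the inverse Laplace transform of $1/(p\,m(p))$. Deforming the contour gives
$$\kappa(t)=Ce^{p_0t}+\int_0^1\frac{e^{-xt}\,dx}{x\,[(\beta+\log(1/x-1))^2+\pi^2]}.$$
The bracket does not vanish, because $\operatorname{Im}\beta=\pi/2$. Hence
$$|\kappa(t)|\lesssim\frac1{\log(2+t)},\qquad\kappa'\in L^1(0,\infty),\qquad\frac1{|m(i\tau)|}\lesssim\omega(\tau):=\frac1{\log(2+1/|\tau|)}.\tag{5.1}$$
Define $\mathcal Kg(t)=\int_0^t\kappa(t-s)g(s)\,ds$.

Let $I=[0,T]$ or $I=[0,\infty)$. For $y$ on $I$, put $c_0(y)=\|y'\|_2$ and
$$c_j(y)=\inf_{\tilde y}\big(2^{-j/2}\|y-\tilde y\|_2+2^{j/2}\|\tilde y'\|_2\big),\qquad j\ge1.$$
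These are the usual $K$-functionals measuring $\dot H^{1/2}$ size at time scale $2^j$. Set
$$[y]=\sum_{j\ge0}\frac{c_j(y)}{\langle j\rangle}+\Big(\sum_{j\ge0}\frac{c_j(y)^2}{\langle j\rangle}\Big)^{1/2},\qquad\|y\|_\flat=\|y\|_\infty+\sup_jc_j(y).$$
We use three immediate properties.

* We have $c_{j+1}\le\sqrt2\,c_j$, and $c_j(\Phi\circ y)\le\operatorname{Lip}(\Phi)\,c_j(y)$.
* For $y\in C^1$, the quantity $[y]$ is finite and continuous in $T$, and tends to $0$ as $T\to0$. For continuity, extend the approximants by constants.
* Bounds that are uniform in $T$ pass to $[0,\infty)$, by weak compactness.

Choose near-minimizers $y^{(j)}$, with $y^{(0)}=y$. By truncation we may assume $\|y^{(j)}\|_\infty\le\|y\|_\infty$. If $j\ge1$ and $2^j\ge T$, Poincaré's inequality lets us take $y^{(j)}$ to be the mean of $y$. Then $y_j=y^{(j)}-y^{(j+1)}$ satisfies
$$y'=\sum_j y_j',\qquad2^{-j/2}\|y_j\|_2+2^{j/2}\|y_j'\|_2+\|y_j\|_\infty\lesssim c_j(y).\tag{5.2}$$

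**Lemma 8.**

(I) If $\|g\|_1+2^{j/2}\|g\|_2\le1$, then $\|\mathcal Kg\|_\infty+[\mathcal Kg]\lesssim\langle j\rangle^{-1}$.

(II) If $2^{-j/2}\|y\|_2+2^{j/2}\|y'\|_2+\|y\|_\infty\le1$, then $\|\mathcal Ky'\|_\infty\lesssim\langle j\rangle^{-1}$ and
$$c_k(\mathcal Ky')\lesssim\langle j\rangle^{-1}2^{-|k-j|/4}+\langle k\rangle^{-2}1_{k\ge j}.\tag{5.3}$$
In particular $[\mathcal Ky']\lesssim\langle j\rangle^{-3/2}$.

If $I=[0,\infty)$, then $\mathcal Kg$ and $\mathcal Ky'$ tend to $0$ at infinity.

*Proof.* Splitting frequencies at $2^{-k}$ gives, for $k\ge1$,
$$c_k(v)^2\lesssim\int2^k(1+2^k|\tau|)^{-2}|\widehat{v'}|^2d\tau.$$
Also $\omega(\tau)\lesssim\langle k\rangle^{-1}(1+2^k|\tau|)^{1/8}$. Therefore, if $|\widehat{v'}|\lesssim\omega^n|\hat g|$ with $n\in\{1,2\}$, then
$$c_0(v)\lesssim\|g\|_2,\qquad c_k(v)\lesssim\langle k\rangle^{-n}\min(\|g\|_1,2^{k/2}\|g\|_2)\quad(k\ge1).\tag{5.4}$$

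(I) Extend $g$ by zero. The bound on $[\mathcal Kg]$ follows from (5.4) with $n=1$. Splitting the integral at $t-s=2^{j/2}$ gives
$$|\mathcal Kg|\lesssim2^{j/4}\|g\|_2+\langle j\rangle^{-1}\|g\|_1.$$

(II) Extend $y$ linearly to zero over an interval of length $2^j$ beyond each endpoint of $I$. On $I$ we have $\mathcal Ky'=v_1-v_2$, where
$$v_1=(1_{t>0}\kappa)*y',\qquad v_2=\kappa(|\cdot|)*(1_{t<0}y').$$
Since $\hat v_1=\hat y/m(i\tau)$, the bound on $\omega$ and Cauchy–Schwarz give
$$2^{-j/2}\|v_1\|_2+\|v_1\|_\infty\lesssim\langle j\rangle^{-1}.$$
This proves (5.3) for $v_1$ when $k>j$. For $k\le j$, use (5.4) with $g=y'$.

For $v_2$, the function $g=1_{t<0}y'$ obeys the bounds in (I), so $\|v_2\|_\infty\lesssim\langle j\rangle^{-1}$. Moreover
$$\widehat{v_2'}=\Big(\frac1{m(i\tau)}-\frac1{m(-i\tau)}\Big)\hat g=O(\omega^2)\,\hat g,$$
because $|m(i\tau)-m(-i\tau)|\le\pi$. Now apply (5.4) with $n=2$.

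The limit in (I) follows from dominated convergence. In (II), use $\mathcal Ky'=\kappa(0)y-\kappa\, y(0)+\kappa'*y$ and $y(t)\to0$. ∎

**Lemma 9.** The following estimates hold.

(a) $\|\mathcal K(y'a)\|_\infty\lesssim[y](\|a\|_\infty+[a])$, and
$$[\mathcal K(y'a)]\lesssim\|a\|_\infty\sum_j\langle j\rangle^{-3/2}c_j(y)+[y][a].$$

(b) $\|\mathcal KE'\|_\infty+[\mathcal KE']\lesssim\|E\|_\flat$.

(c) For $t\in I$ and $l\ge0$,
$$2^{l/2}\big\|\widehat{1_{[0,t]}y'}\big\|_{L^2(|\tau|\le2^{-l})}\lesssim\sum_jc_j(y)\min(1,2^{(l-j)/2}).$$
Consequently $\big\||\tau|^{-s}\widehat{1_{[0,t]}y'}\big\|_2\lesssim_s[y]$ for $0\le s<1/2$.

If $I=[0,\infty)$ and the right sides are finite, the functions in (a) and (b) tend to $0$ at infinity.

*Proof.* (a) Telescoping the products $(y^{(j)})'a^{(j)}$ gives
$$y'a=\sum_j\big((y_ja^{(j)})'+g_j\big),\qquad g_j=(y^{(j+1)})'a_j-y_j(a^{(j)})'.$$
By (5.2), $g_j$ is a multiple of size $O(c_j(y)c_j(a))$ of a function as in (I). Likewise, $y_ja^{(j)}$ is a multiple of size $O\big(c_j(y)(\|a\|_\infty+c_j(a))\big)$ of a function as in (II). Sum the bounds of Lemma 8, using
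$$\sum_j\langle j\rangle^{-1}c_j(y)c_j(a)\le[y][a].$$
The resulting series converges uniformly, which also gives the limit at infinity.

(b) The bound on $[\mathcal KE']$ follows from (5.2) and (II). The other assertions follow from (5.1) and
$$\mathcal KE'(t)=\kappa(t)(E(t)-E(0))+\int_0^t\kappa'(s)(E(t-s)-E(t))\,ds.$$
For the limit, note that $E'\in L^2$ implies $E(t-s)-E(t)\to0$ for each fixed $s$.

(c) Use (5.2). For $j\ge l$, apply Plancherel. For $j<l$, integrate by parts to get $\widehat{1_{[0,t]}y_j'}=O(c_j)+i\tau\,\widehat{1_{[0,t]}y_j}$. The resulting bound is $O(\langle l\rangle[y])$, and summing over $l$ gives the last claim. ∎

## 6. The radiation at low frequency

Let $A_1=\{r\le2\}$, and let $A_R=\{R\le r\le2R\}$ for $R=2,4,\dots$. On an admissible interval define
$$B=\sup_t\|w(t)\|_Y+\sup_R\Big(R^{-5/4}\|w\|_{L^2L^2(A_R)}+R^{-1/2}\|Dw\|_{L^2L^2(A_R)}\Big).$$
Note that $\varepsilon\lesssim B$.

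**Lemma 10.** If $B\le1$, then
$$\|N\|_{L^1L^2(A_R)}+R^{1/2}\|N\|_{L^2L^2(A_R)}\lesssim R^{-1/16}\varepsilon B.\tag{6.1}$$

*Proof.* For $R=1$, use (3.4), (4.2) and $\|w\|_{L^\infty(A_1)}\lesssim\|Dw\|_{L^2(A_1)}$.

Let $R\ge2$. We have $\sup_{A_R}|w|^2\lesssim R^{-1}\|w\|_{L^2(A_R)}\|Dw\|_{L^2(A_R)}$. Together with (2.5), this gives on $A_R$
$$\|w\|_{L^\infty L^\infty}\lesssim BR^{-1/2},\qquad\|w\|_{L^2L^\infty}\lesssim BR^{3/8},\qquad\|w\|_{L^4L^\infty}\lesssim BR^{-1/16}.$$
The last bound and (4.2) give $\|w\,Dw\|_{L^2L^\infty}\lesssim\varepsilon BR^{-9/16}$. Hölder's inequality then bounds the four terms of (3.4) by $\varepsilon B$ times the following powers.

| term | $L^1L^2(A_R)$ | $L^2L^2(A_R)$ |
|---|---|---|
| $(w\,Dw)\cdot Dw$ | $R^{-9/16}R^{1/2}$ | $R^{-9/16}$ |
| $R^{-2}w\cdot Dw$ | $R^{-2}R^{3/8}R^{9/8}$ | $R^{-2}R^{3/8}$ |
| $R^{-2}z'w$ | $R^{-2}R^{5/4}$ | $R^{-2}R^{5/4}$ |
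| $R^{-1}z'w^2$ | $R^{-1}R^{-1/2}R^{5/4}$ | $R^{-1}$ |

Each entry satisfies (6.1). ∎

**Proposition 11.** If $[z]$ is small, then $B\lesssim\delta+[z]$.

*Proof.* Rewrite (3.3) as
$$(i\partial_t+\Delta_1)w=-iz'/r+F_0+N,\qquad F_0=-V_\mu w+\frac{iz'\mu^2}{r(r^2+\mu^2)}.$$
Extend the forcing by zero outside $[0,T]$. By (4.2),
$$\int_0^\infty\|F_0(s)\|_{L^2_t}(s^{1/2}+s)\,ds\lesssim\varepsilon.$$

Estimate (4.2) also controls the gradient part of $\|w\|_Y$ and the region $A_1$. It therefore suffices to bound three quantities for each term $v$ in Duhamel's formula: the two sums in $\|v(t)\|_Y$, and
$$\sup_{r\ge1}r^{-1/4}\|v(r)\|_{L^2_t},\qquad\sup_{r\ge1}r^{1/2}\|v_r(r)\|_{L^2_t}.$$

*Free term.* Plancherel in $t$ gives
$$\|e^{it\Delta_1}f(r)\|_{L^2_t}^2=\pi\int|J_1(r\xi)\hat f|^2\,\xi\,d\xi,\tag{6.2}$$
and similarly for the derivative. Since $|J_1(x)|\lesssim\min(1,x^{1/4})$ and $|J_1'(x)|\lesssim x^{-1/2}$, the free term contributes $O(\delta)$.

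*The terms $F_0$ and $N$.* After a Laplace transform in $t$, the solution operator has kernel $-I_1(\nu r_<)K_1(\nu r_>)$ with respect to $s\,ds$. Here $\nu^2=-ip$, $\operatorname{Re}\nu>0$, and $r_<$, $r_>$ are the smaller and larger of $r$, $s$.

By the standard Bessel bounds, this kernel is $O(1)$ and its $r$-derivative is $O((rs)^{-1/2})$, uniformly in $p$. The solution with forcing $F$ therefore satisfies
$$\|v(r)\|_{L^2_t}\lesssim\int\|F(s)\|_{L^2_t}s\,ds,\qquad r^{1/2}\|v_r(r)\|_{L^2_t}\lesssim\int\|F(s)\|_{L^2_t}s^{1/2}ds.\tag{6.3}$$
The second bound is the radial form of the smoothing estimate of [KPV].

For $F_0$, use (6.3), and use the dual of (6.2) to bound $\|v\|_{L^\infty L^2}$. The contribution is $O(\varepsilon)$.

For $N$, Minkowski's inequality and (6.2) give
$$\|v\|_{L^\infty L^2}+\sup_r\|v(r)\|_{L^2_t}\lesssim\|N\|_{L^1L^2}.$$
For the derivative we use (6.3). By (6.1), the contribution is $O(\varepsilon B)$ if $B\le1$.

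*The source $-iz'/r$.* Here $\hat v(t,\xi)=-\xi^{-1}\int_0^te^{-i(t-s)\xi^2}z'(s)\,ds$. Lemma 9(c) gives
$$\|\Pi_kv(t)\|_2\lesssim\sum_jc_j(z)\min(1,2^{k-j/2}).$$
Both sums in the $Y$ norm are thus $\lesssim\sum_jc_j(z)/\langle j\rangle\le[z]$.

The Laplace transform of $v$ is that of $z'$ multiplied by
$$-\frac{1-\nu rK_1(\nu r)}{pr}=O(r^{1/4}|p|^{-3/8}).$$
Applying $\partial_r+1/r$ to this multiplier gives $iK_0(\nu r)=O(r^{-1/2}|p|^{-1/4})$. Lemma 9(c) bounds the remaining two quantities by $[z]$.

We have shown that $B\lesssim\delta+[z]+\varepsilon B$ whenever $B\le1$. On a compact interval, (4.2) alone gives $N\in L^2L^2$, so the same formulas show that $w\in C_tY$. The other parts of $B$ are continuous in $T$, since $\|Dw(t)\|_2\lesssim\varepsilon$. A continuity argument in $T$ finishes the proof. ∎

## 7. The modulation law

Use the bilinear pairing $\langle f,g\rangle=\int fg\,r\,dr$ and the explicit free solution
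$$g_t=\frac{1-e^{-r^2/(4(1+it))}}r,\qquad\partial_tg_t=i\Delta_1g_t,\qquad\hat g_t=\xi^{-1}e^{-(1+it)\xi^2}.$$
Set $\Lambda(t)=-2\langle w(0),g_t-g_0\rangle$.

**Proposition 12.** On an admissible interval with $B\le1$,
$$z-z(0)=\mathcal K\big(\Lambda'+z'\log|z|^2+E'\big),\qquad\|E\|_\flat\lesssim(\varepsilon B)^{1/2}.\tag{7.1}$$
Moreover $[\mathcal K\Lambda']\lesssim\delta$.

*Proof.* The $1/r$ tails of $g_t$ and $h_\mu$ cancel, leaving $O(r^{-3})$. So
$$M(t,s)=\langle w(s),g_{t-s}-h_{\mu(s)}\rangle$$
converges absolutely. By (3.3) and $H_\mu h_\mu=0$,
$$\partial_sM=z'\langle h_\mu,h_\mu-g_{t-s}\rangle+i\langle V_\mu w,g_{t-s}\rangle-i\langle N,g_{t-s}-h_\mu\rangle-\langle w,\partial_sh_\mu\rangle.\tag{7.2}$$
Substituting $x=r^2$ gives
$$2\langle h_\mu,h_\mu-g_\tau\rangle=-1+\int_0^\infty\frac{e^{-x/(4(1+i\tau))}}{x+\mu^2}\,dx=k_0(\tau)-\log\mu^2+\varrho(\tau,\mu),$$
where $k_0(\tau)=\beta+\int_0^\tau(1-e^{-s})\,ds/s$. The expansion of the exponential integral at $0$, and our choice of $\beta$, give
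$$|\varrho|+\langle\tau\rangle|\partial_\tau\varrho|\lesssim\langle\tau\rangle^{-1}\log(2+\tau).$$

Integrating (7.2) over $[0,t]$, we obtain
$$k_0*z'=\Lambda+\int_0^tz'\log\mu^2\,ds+E,$$
where
$$\begin{aligned}E(t)={}&2M(t,t)-2M(0,0)+2\int_0^t\langle w,\partial_sh_\mu\rangle\,ds+2i\int_0^t\langle N,g_{t-s}-h_\mu\rangle\,ds\\&-\int_0^t\big(z'\varrho(t-s,\mu)+2i\langle V_\mu w,g_{t-s}\rangle\big)\,ds.\end{aligned}$$
The Laplace transform of $k_0$ is $m(p)/p$, so this is the identity in (7.1).

We now estimate the four parts of $E$. For a function defined on $\mathbb R$, mollification gives
$$c_j(E)\lesssim2^{-j/2}\sup_{0<\sigma\le2^j}\|E(\cdot+\sigma)-E\|_2,\qquad j\ge1.\tag{7.3}$$

*The boundary term.* We have $|M(t,t)|\lesssim\varepsilon$. By (4.2) and the definition of $B$,
$$\|M(t,t)\|_{L^2_t}\lesssim\sum_RR^{-2}(\varepsilon R^{17/8})^{1/2}(BR^{5/4})^{1/2}\lesssim(\varepsilon B)^{1/2}.$$
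The derivative of $M(t,t)$ is (7.2) at $s=t$, plus $i\langle w,\Delta_1g_0\rangle$. It is $O(\varepsilon)$ in $L^2_t$ by (4.2) and (6.1).

*The term with $\partial_sh_\mu$.* Since $|\partial_sh_\mu|\lesssim|z'|\langle r\rangle^{-3}$, the integrand is $O(\varepsilon B)$ in $L^1_t\cap L^2_t$. This suffices by (7.3).

*The term with $N$.* Write it as
$$\int_0^T1_{t>s}\,n_s(t-s)\,ds,\qquad n_s(\tau)=\langle N(s),g_\tau-h_{\mu(s)}\rangle.$$
The bound $|g_\tau|+h_\mu\lesssim\langle r\rangle^{-1}$, the formula for $\hat g_\tau$, and Plancherel give
$$\|n_s\|_\infty+\|n_s\|_{\dot H^{1/2}(\mathbb R)}+\|n_s'\|_2\lesssim\|\langle r\rangle^{1/32}N(s)\|_2.$$
By (6.1), the right side is $O(\varepsilon B)$ in $L^1_s\cap L^2_s$. The first two norms bound the $\sigma$-increment of $1_{\tau>0}n_s$ in $L^2$, with a factor $\sigma^{1/2}$. Minkowski's inequality and (7.3) then bound the supremum and each $c_j$, $j\ge1$, by $C\varepsilon B$. The derivative is $n_t(0)+\int_0^tn_s'(t-s)\,ds$, which is also $O(\varepsilon B)$ in $L^2$.

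*The last integral.* By (4.2), $\|z'\|_2+\|\langle r\rangle^{15/8}V_\mu w\|_{L^2L^2}\lesssim\varepsilon$. We have
$$|g_\tau|\lesssim\min(r/\langle\tau\rangle,1/r),\qquad|\partial_\tau g_\tau|\lesssim r\langle\tau\rangle^{-2}e^{-r^2/(4\langle\tau\rangle^2)}.$$
So the kernel $\varrho$, uniformly in $\mu$, and the $L^2$-valued kernel $\langle r\rangle^{-15/8}g_\tau$ are both $O(\langle\tau\rangle^{-3/4})$. Their $\tau$-derivatives are $O(\langle\tau\rangle^{-7/4})$.

Extended by zero to $\tau<0$, these kernels lie in $L^2_\tau$, and their $\sigma$-increments are $O(\min(\sigma,\sigma^{1/4}))$ in $L^1_\tau$. Young's inequality and (7.3) bound this term by $C\varepsilon$ in $\|\cdot\|_\flat$. This proves (7.1).

*The data term.* Up to a constant, $\Lambda$ is the sum of the pieces
$$\Lambda_k=-2\int e^{-(1+it)\xi^2}\,\widehat{\Pi_kw(0)}\,d\xi$$
and a high-frequency piece of size $O(\varepsilon)$ in $H^1(\mathbb R)$. By Plancherel, $\Lambda_k$ is $O(\|\Pi_kw(0)\|_2)$ times a function as in Lemma 8(II), with $j=2k$. Hence
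$$c_l\Big(\sum_k\mathcal K\Lambda_k'\Big)\lesssim\sum_{k\ge1}\|\Pi_kw(0)\|_2\big(k^{-1}2^{-|l-2k|/4}+\langle l\rangle^{-2}1_{l\ge2k}\big).$$
Use Young's inequality for the first term and the triangle inequality for the second. This gives $[\mathcal K\Lambda']\lesssim\|w(0)\|_Y\lesssim\delta$. ∎

## 8. Proof of Theorem 1

**The linear solution.** Put
$$\zeta_1(t)=z(0)+\ell(e^{-itH}w(0)),\qquad w_1=e^{-itH}w(0)-(\zeta_1-z(0))h.$$
Then $w_1(0)=w(0)$, $\ell(w_1)=0$, and
$$(i\partial_t-H)w_1=-i\zeta_1'h,\qquad(i\partial_t-\tilde H)Lw_1=0.$$
The proofs of Lemma 5 and Propositions 7, 11 and 12 apply to $(w_1,\zeta_1)$, with $\mu\equiv1$, $N=0$ and $Lw_1$ in place of $\psi$. No smallness is needed, and the term $\log\mu^2$ is absent. On every $[0,T]$ we get
$$\zeta_1-z(0)=\mathcal K(\Lambda'+E_1'),\qquad\|E_1\|_\flat\lesssim\varepsilon^{1/2}(\delta+[\zeta_1])^{1/2}.\tag{8.1}$$
Lemma 9(b) and $\varepsilon\lesssim\delta$ now give $[\zeta_1]\lesssim\delta$.

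By (3.1), we can write $\phi_0=w(0)+(z(0)-1)h+f_0$, where
$$\|f_0\|_{H^1_e}\lesssim|z(0)-1|+\|Dw(0)\|_2+\|w(0)\|_4^2\lesssim\delta.$$
Thus $\zeta-\zeta_1=\ell(e^{-itH}f_0)$. The functional $\ell$ is bounded on $L^2$, and the spectrum of $H$ is absolutely continuous. Hence
$$\|\zeta-\zeta_1\|_\infty\lesssim\|f_0\|_2,\qquad\zeta(t)-\zeta_1(t)\to0\quad(t\to\pm\infty).\tag{8.2}$$

**The bootstrap.** Let $[0,T]$ be admissible, with $T<T_*$ and $[z]$ small. Put $a=\log|z|^2$, so that $\|a\|_\infty\lesssim1$ and $[a]\lesssim[z]$. Subtracting (8.1) from (7.1) gives
$$z-\zeta_1=\mathcal K(z'a)+\mathcal K(E-E_1)'.\tag{8.3}$$
Since $c_j(z)\lesssim2^{j/2}\varepsilon$, for every $J\ge1$ we have
$$\sum_j\langle j\rangle^{-3/2}c_j(z)\lesssim2^{J/2}\varepsilon+J^{-1/2}[z].$$
Lemma 9 and Propositions 11 and 12 therefore give
$$[z]\lesssim2^{J/2}\delta+J^{-1/2}[z]+[z]^2+\delta^{1/2}(\delta+[z])^{1/2}.$$
Fix $J$ large depending on $K$. Continuity in $T$ shows that $[z]\lesssim\delta$ on every admissible interval. It follows that
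$$B+[z]+\|z-\zeta_1\|_\infty\lesssim\delta,\qquad\|E-E_1\|_\flat\lesssim(\varepsilon\delta)^{1/2}.\tag{8.4}$$

By (8.2), $|z-\zeta|\lesssim\delta$. For small $\delta_K$, this keeps $z$ in $\mathcal A_{2K}$. Hence every $[0,T]$ with $T<T_*$ is admissible, and
$$\|u-Q_\zeta\|_Y\lesssim\|w\|_Y+|z-\zeta|\lesssim\delta.$$

**Asymptotics.** Let $T_*=\infty$. Lemma 9, (8.2) and (8.3) give $z-\zeta\to0$. Proposition 7 gives scattering, and the RAGE theorem then gives $\psi(t)\to0$ in $L^2(r<R)$ for each $R$. By (3.5), the same holds for $Dw(t)$.

Thus $w(t)\to0$ uniformly on bounded sets. Since $|w|\lesssim\delta r^{-1/2}$ by (2.5), we get $\|w(t)\|_\infty\to0$. This proves Theorem 1. ∎

## 9. Proofs of the remaining results

For $f\in\dot H^1_e$, put $f^\circ=f-\ell(f)h$. The linear case of Lemma 5 gives $\|Df^\circ\|_2\lesssim\|Lf\|_2$.

**Lemma 13.** If $f\in L^2$ is localized to $\sqrt H\approx2^{-n}$, with $n$ large, then
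$$|\ell(f)|\lesssim n^{-1}\|f\|_2,\qquad\|Df^\circ\|_2\lesssim2^{-n}\|f\|_2,$$
$$\|\Pi_kf^\circ\|_2\lesssim\big(2^{-|k-n|}+n^{-1}1_{k\ge n}\big)\|f\|_2.$$
In particular $\|f^\circ\|_Y\lesssim n^{-3/2}\|f\|_2$.

*Proof.* The first bound follows from (2.3). The second follows from $\|Lf\|_2=\|\sqrt Hf\|_2$, and it implies the third for $k\le n$.

For $k>n$, write $f=-\Delta_1F-V_1F$, where $F=H^{-1}f$. Since $|J_1(x)|\le x$,
$$\|\Pi_kf\|_2\lesssim4^{-k}(\|F\|_2+\|rV_1F\|_1)\lesssim4^{n-k}\|f\|_2.$$
Combine this with the first bound and $\|\Pi_kh\|_2\lesssim1$. ∎

**Prescribing the linear path.** Let $\mathcal P$ be the space of functions
$$y(t)=\int e^{-it\tau}b(\tau)\,d\tau,\qquad b\in C_c^\infty(0,\infty).$$
Suppose that $b$ is supported near $0$. Let $f$ have $H$-Fourier transform $2\xi b(\xi^2)/\ell(\phi_\xi)$, and put $W[y]=f^\circ$. The data with $z(0)=1$ and $w(0)=W[y]$ have
$$\zeta_1(t)=1+y(t)-y(0).$$
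If $b$ is supported where $\tau\approx4^{-n}$, then (2.3) gives
$$\|f\|_2\approx n2^{-n}\|y\|_{L^2(\mathbb R)}.\tag{9.1}$$
For fixed $y\in\mathcal P$, Lemma 13 therefore yields
$$\|W[y(\cdot/\lambda)]\|_Y\lesssim_y(\log\lambda)^{-1/2}\qquad(\lambda\to\infty).\tag{9.2}$$

The space $\mathcal P$ is dense in $C_0([0,\infty))$. Indeed, the Fourier transform of an annihilating measure is holomorphic in a half-plane, continuous up to the boundary, and zero on a half-line. It therefore vanishes identically. By adding a small multiple of a fixed element of $\mathcal P$, we can also match the value at $0$ exactly.

### Proof of Corollary 3

(a) Approximate $\Gamma-\Gamma(\infty)$ uniformly by $y\in\mathcal P$ with $y(0)=1-\Gamma(\infty)$. Take $w(0)=W[y(\cdot/\lambda)]$, so that $\zeta_1(t)=\Gamma(\infty)+y(t/\lambda)$. For large $\lambda$, the claim follows from (9.2), (8.2) and Theorem 1.

(b) Choose $c$ with $e^c=z_\infty$, and put $\Gamma(t)=z_\infty\exp(-c/(1+it))$. This path avoids $0$, and $\Gamma(0)=1$, $\Gamma(\pm\infty)=z_\infty$. Expanding the exponential shows that $\Gamma-z_\infty=\int_0^\infty e^{-it\tau}b\,d\tau$ with $b\in L^1$. So the approximation in (a) can be made uniform on all of $\mathbb R$.

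(c) Choose $y_n\in\mathcal P$ with $y_n(0)=0$, such that the curve $1+y_n([0,\infty))$ lies in $\mathcal A_{2K}$ and passes within $1/n$ of every point of $\mathcal A_K$. Let $\eta'>0$ be small. Choose rapidly increasing $\lambda_n$, and disjoint sets $I_n=\{s_n\le|t|\le s_n'\}$ with $s_n\to\infty$, such that
$$\|W[y_n(\cdot/\lambda_n)]\|_Y\le2^{-n}\eta',\qquad|y_n(t/\lambda_n)|\le2^{-n}\eta'\quad(t\notin I_n).$$
Take $w(0)=\sum_nW[y_n(\cdot/\lambda_n)]$. Then $\zeta_1=1+\sum_ny_n(t/\lambda_n)$ stays in $\mathcal A_{3K}$ for $t\ge0$. By dominated convergence, $\zeta_1=1+y_n(t/\lambda_n)+o(1)$ uniformly on $I_n$. Apply (8.2) and Theorem 1. ∎

### Proof of Corollary 2

(b) As long as $\zeta\in\mathcal A_2$, Theorem 1 gives
$$|\zeta-1|\lesssim\|\nabla(Q_\zeta-Q)\|_2\lesssim\gamma.$$
By continuity, this holds for all time.

(a) Theorem 1 gives global existence and $\sup_t\|u(t)-Q\|_Y\lesssim\|u_0-Q\|_*$. Now apply (b) with each $t$ as the initial time.

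(c) The function $\phi_0$ differs from $\frac12(U_0-2h)$ by a function of $H^1_e$ norm $O(\|u_0-Q\|_X)$. So $\|\phi_0\|_X\lesssim\|u_0-Q\|_X$. Summing Lemma 13 over dyadic pieces gives $\|\phi_0\|_Y\lesssim\|\phi_0\|_X$.

In the chart centred at $z=1$ we have $\phi_0=w/(1+|w|^2)$. Thus (3.1) gives $\|u_0-Q\|_Y\lesssim\|\phi_0\|_Y$.

Since $e^{-itH}$ is an isometry of $X$, we also have $|\zeta-1|\lesssim\|\phi_0\|_X$. Since $H^1_e$ is dense in $X$, the argument for (8.2) gives $\zeta(t)\to1$. Theorem 1 completes the proof.

(d) Repeat the construction of Corollary 3(c) with $y_n=\gamma y$ and $\eta'\le\gamma$, where $0\ne y\in\mathcal P$ and $y(0)=0$. Then $\|u_0-Q\|_*\lesssim\gamma$, and neither $\zeta(t)$ nor $u(t)$ converges. As just shown, $u_0-Q\in X$ would force $\zeta(t)\to1$. ∎

### Proof of Theorem 4

Fix a real function $\vartheta\ne0$ with $\hat\vartheta\in C_c^\infty(-1,1)$, and a small constant $\sigma>0$. Put
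$$\tau_n=4^{-n},\qquad\lambda_n=n^24^n,\qquad y(t)=\sigma n^{-1/2}e^{-i\tau_nt}\vartheta(t/\lambda_n).$$
Take $z(0)=1$ and $w(0)=W[y]$. By (9.1), $\|f\|_2\approx\sigma n^{3/2}$. For $s>3/2$, Lemma 13 gives
$$\|w(0)\|_Y\lesssim\sigma,\qquad\|Dw(0)\|_2\lesssim n^{3/2}2^{-n},\qquad\sum_kk^{-s}\|\Pi_kw(0)\|_2\lesssim_s n^{3/2-s}.$$
Interpolation gives $\|w(0)\|_4\to0$. By (3.1), the first two terms in the theorem tend to zero.

Next, $\|\zeta_1-1\|_\infty\to0$, and (8.2) gives $\|\zeta-1\|_\infty\to0$. Since
$$\|De^{-itH}\phi_0\|_2\lesssim|\zeta(t)-1|+\|L\phi_0\|_2,$$
the third term tends to zero as well.

Theorem 1 applies with $K=2$, so the solutions are global. Put $v=z-\zeta_1$, $a=\log|z|^2$ and $\|\cdot\|_\sharp=\|\cdot\|_\infty+[\,\cdot\,]$. Below, $o(1)$ refers to $n\to\infty$.

By Section 8, $[y]+[z]+\|a\|_\sharp\lesssim\sigma$. Since $\varepsilon\to0$, (8.3), (8.4) and Lemma 9 give
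$$\|v-\mathcal K(z'a)\|_\sharp=o(1),\qquad\|v\|_\sharp\lesssim\sigma^2+o(1).$$
On the disc $|z-1|\lesssim\sigma$, the function $\log|z|^2-2\operatorname{Re}(z-1)$ has size $O(\sigma^2)$ and Lipschitz constant $O(\sigma)$. Hence $\|a-2\operatorname{Re}y\|_\sharp\lesssim\sigma^2+o(1)$. Since $z'=y'+v'$, Lemma 9(a) gives
$$v=\mathcal K(2y'\operatorname{Re}y)+O(\sigma^3)+o(1)\quad\text{in }L^\infty(0,\infty).$$

Now compute
$$2y'\operatorname{Re}y=\tfrac12(y^2+|y|^2)'-iF_n,\qquad F_n(t)=\sigma^2n^{-1}\tau_n\,\vartheta(t/\lambda_n)^2.$$
The derivative term contributes $O(\|y\|_\infty^2)=o(1)$, because $\kappa'\in L^1$. For the other term, evaluate the Laplace transform at $p=1/\lambda_n$:
$$\|\mathcal KF_n\|_\infty\ge\frac1{|m(1/\lambda_n)|}\int_0^\infty e^{-t/\lambda_n}F_n(t)\,dt=\frac{\sigma^2n}{|m(1/\lambda_n)|}\int_0^\infty e^{-s}\vartheta(s)^2ds\gtrsim\sigma^2.$$

Fix $\sigma$ small enough that this dominates the $O(\sigma^3)$ error. Then $\sup_t|z(t)-1|\gtrsim\sigma^2$ for all large $n$. Since $\|\nabla(u-Q_z)\|_2\lesssim\varepsilon\to0$, we conclude that $\sup_t\|\nabla(u(t)-Q)\|_2\gtrsim\sigma^2$. ∎

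The drift comes from the fact that $\log|z|^2\,dz$ is not a closed form. Each small loop of the linear path displaces the soliton in proportion to the area it encloses, and these displacements accumulate.
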